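\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}\newcommand{\Od}{\Omega_\delta}\newcommand{\pa}{\partial}
\newcommand{\hm}{\operatorname{hm}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\renewcommand\Re{\operatorname{Re}}\renewcommand\Im{\operatorname{Im}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rema}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lmma}[defn]{Lemma}\newtheorem{prop}[defn]{Proposition}
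\newtheorem{thrm}[defn]{Theorem}\newtheorem{corl}[defn]{Corollary}

\title{Domino tilings of domains with general flat boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider uniform domino tilings of domains $\Od$ of mesh size $\delta$ that approximate a finitely connected domain $\Omega$ in the plane or on a cylinder. We impose no combinatorial structure on the boundary, and only ask that the boundary height be flat, in a sense that allows oscillations of order $\delta^{-\alpha}$ for any $\alpha<\frac12$. We prove that the height fluctuations are asymptotically the Gaussian Free Field in $\Omega$ plus an independent harmonic function with discrete Gaussian boundary values. This extends the theorem of Chelkak and Deiman on black-and-white Temperleyan cylinders and settles the case of domains composed of $2\times2$ blocks. The proof rests on a priori estimates for the argument of the dimer coupling function.
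\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $\Od$ be a domain made of squares of a checkerboard of mesh size $\delta$. Its domino tilings are the \emph{dimer covers} of the adjacency graph of these squares, and we choose one of them uniformly at random. Thurston's \emph{height function} $h$ lives on the corners of the squares, which we call \emph{lattice points}. Along a side that has a black square on its left, $h$ changes by $-\frac34$ if the side is crossed by a domino and by $\frac14$ otherwise. The increments of $h$ along the boundary and its additive monodromies are deterministic. The \emph{height fluctuations} $\hbar_\delta=h-\E h$ are therefore single-valued and constant on each boundary component.

Kenyon \cite{Ken00,Ken01} proved that $\hbar_\delta$ converges to the Gaussian Free Field (GFF) in simply connected \emph{Temperleyan} domains. The Kenyon--Okounkov conjecture \cite{KO07} predicts the same limit whenever the limit shape is horizontal, whatever the microscopic structure of the boundary. The known proofs require special boundaries: piecewise Temperleyan or hedgehog ones \cite{Rus18,Rus21}, boundaries adapted to spanning trees \cite{BLR20,Las21}, or polygons \cite{BGG26,Hua26}. For lozenge tilings, Laslier \cite{Las19} showed that bounded perturbations of the boundary height do not affect the \emph{local} limit.

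In multiply connected domains one expects an additional discrete Gaussian \emph{instanton component}. It was identified for Temperleyan domains with holes by Nicoletti \cite{Nic25}; see also \cite{Bas23,BN25,BGG26}. Chelkak and Deiman \cite[Theorem~1.7]{CD26} treated cylinders whose two boundary components are Temperleyan of different colors. Following \cite{CLR23}, they derive the limit from general properties of the inverse Kasteleyn matrix, and Basok \cite{Bas25} extended this derivation to all topologies. These general arguments take as input bounds on that matrix and Dirichlet boundary conditions for the correlations. In \cite{CD26} the input comes from the Temperleyan structure, and it is pointed out there that convergence is open even for domains composed of $2\times2$ blocks.

In this paper we obtain the input from the boundary height alone. This removes the Temperleyan hypothesis, for any number of boundary components.

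\subsection{Setup and compactness of the dimer coupling functions}
Let $\Omega$ be a bounded domain in $\C$, or in the cylinder $\C/\Z$ (in which case $\delta^{-1}\in2\Z$). Assume that it has boundary components $\pa_0\Omega,\dots,\pa_\fg\Omega$, $\fg\ge0$, none of which is a point. Each $\Od$ is the interior of a union of grid squares, is connected and tileable, and has $\fg+1$ boundary components $\pa_j\Od$. The domains $\Od$ are uniformly bounded and converge to $\Omega$ in the Carath\'eodory sense. No regularity of the boundaries is assumed. We normalize $\hbar_\delta$ to vanish on $\pa_0\Od$.

\begin{defn}\label{def:flat}
The domains $\Od$ are \emph{$\alpha$-flat} if there exist $C>0$ and multivalued harmonic functions $a=a_\delta$ in $\Od$, with the same monodromy as $h$, such that
\begin{itemize}
\item $|\nabla a|\le Cd^{-1}(1+d/\delta)^\alpha$, where $d=\dist(\,\cdot\,,\pa\Od)$;
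\item along each boundary component, $h(p)-a(x)$ oscillates by at most $C$. Here $p$ is an endpoint of a boundary side and $x$ is the center of the square of $\Od$ that has this side.
\end{itemize}
\end{defn}

Let $W$ be the winding of the boundary, traversed with $\Od$ on the left.

\begin{lmma}\label{lem:ex}
Let $0\le\alpha<\frac12$. The domains are $\alpha$-flat if each boundary component satisfies one of the following conditions, with $C$ independent of $\delta$:
\begin{itemize}
\item[(a)] $h$ is single-valued along it and $|h(p)-h(q)|\le C(1+|p-q|/\delta)^\alpha$;
\item[(b)] one of the two functions $h\pm\frac1{2\pi}W$ oscillates by at most $C$ over one turn.
\end{itemize}
\end{lmma}

Condition (a) includes all boundaries of bounded height. Condition (b) includes Temperleyan components of either color (see \eqref{eq:turn}), and hence the cylinders of \cite{CD26}. \emph{From now on we assume that the $\Od$ are $\alpha$-flat for some $0\le\alpha<\frac12$.} After adding a combination of harmonic measures to $a$ (see Section~\ref{sec:std}), we can write $\pi a=\Im\Psi$, where $\Psi$ is holomorphic and $\Re\Psi$ is single-valued.

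We identify squares with their centers. Let $K(b,w)=\pm1$, for adjacent black $b$ and white $w$, be a real Kasteleyn matrix of $\Od$. The \emph{coupling function} is $K^{-1}(w,b)$. Locally we can write
\[
K(b,w)=\eta_b\eta_w\cdot(b-w)/\delta,
\]
where $\eta^2=1$ in even rows and $\eta^2=-1$ in odd rows. The function $\eta$ may change sign along non-contractible loops. Write $z^{[+]}=z$ and $z^{[-]}=\bar z$. For lattice points $p,q$ and $s,t\in\{\pm\}$ set
\begin{equation}\label{eq:P}
P_\delta^{[s,t]}(p,q):=\frac1{2\delta}\,e^{\Psi(p)^{[s]}-\Psi(q)^{[t]}}\sum_{w\ni p}\sum_{b\ni q}\eta_w^{[s]}\eta_b^{[t]}K^{-1}(w,b).
\end{equation}

\begin{thrm}\label{thm:K}
Every sequence $\delta\to0$ has a subsequence along which $P_\delta^{[s,t]}\to P^{[s,t]}$ locally uniformly in $\Omega\times\Omega$ off the diagonal. The limits are holomorphic in $z_1^{[s]}$ and $z_2^{[t]}$, and have the same sign monodromy in both variables. The functions
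\[
P^{[+,+]}(z_1,z_2)-\frac1{\pi(z_2-z_1)}\qquad\text{and}\qquad P^{[-,+]}(z_1,z_2)
\]
have no singularity on the diagonal.
\end{thrm}

\subsection{Convergence of height fluctuations}
A \emph{configuration} is a tuple $z_1,\dots,z_n$ whose entries are distinct points of $\Omega$ or boundary components of $\Omega$; the components may be repeated. We evaluate $\hbar_\delta$ at approximating lattice points, or on the corresponding components of $\pa\Od$. With $\mathcal C_n$ the set of $n$-cycles, define
\[
\cA_n:=(-1)^{n-1}\sum_{c\in\mathcal C_n}\ \sum_{s\in\{\pm\}^n}\ \prod_{k=1}^nP^{[s_k,s_{c(k)}]}(z_k,z_{c(k)})\Bigl(\frac{dz_k}{2i}\Bigr)^{[s_k]}.
\]

\begin{thrm}\label{thm:cum}
Along the same subsequence, for each configuration with $n\ge2$, the joint cumulant of $\hbar_\delta(z_1),\dots,\hbar_\delta(z_n)$ converges to
\[
\kappa_n(z_1,\dots,z_n)=\int_{\pa_0\Omega}^{z_1}\cdots\int_{\pa_0\Omega}^{z_n}\cA_n .
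\]
The integration is over disjoint paths that reach $\pa\Omega$ along shortest segments. Moreover, $\kappa_n(z_1,z_2,\dots)\to\kappa_n(\pa_j\Omega,z_2,\dots)$ as $z_1\to\pa_j\Omega$.
\end{thrm}

Let $\hm_j$ be the harmonic measure of $\pa_j\Omega$, and let $Q_{ij}=\int_\Omega\nabla\hm_i\cdot\nabla\hm_j$ for $1\le i,j\le\fg$. The \emph{discrete Gaussian} distribution with center $\mu\in\R^\fg$ gives $k\in\Z^\fg$ a mass proportional to
\[
\exp\bigl(-\tfrac\pi2(k-\mu)\cdot Q(k-\mu)\bigr).
\]
Let $\xi_\mu$ be such a vector minus its mean. The map from $\mu$ to the mean is a homeomorphism of $\R^\fg$: up to a linear change of variables it is the gradient of a strictly convex function, and it commutes with integer translations. Let $\mathbf k_\delta\in\Z^\fg$ be the vector of heights of $\pa_1\Od,\dots,\pa_\fg\Od$, measured from $\pa_0\Od$ and relative to a reference tiling. Let $\mu_\delta$ be the center for which the mean equals $\E\mathbf k_\delta$. Our main result is the following.

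\begin{thrm}\label{thm:main}
Let the domains $\Od$ be $\alpha$-flat with $\alpha<\frac12$, and let $\delta\to0$.

\noindent\textup{(i)} The total variation distance between the law of $\mathbf k_\delta$ and the discrete Gaussian distribution with center $\mu_\delta$ tends to zero.

\noindent\textup{(ii)} For each configuration we have $\E\prod_k\hbar_\delta(z_k)-\E\prod_k\mathfrak h_{\mu_\delta}(z_k)\to0$, where
\[
\mathfrak h_\mu:=\pi^{-1/2}\,\mathrm{GFF}_\Omega+\sum_{j=1}^\fg(\xi_\mu)_j\hm_j .
\]
Here $\mathrm{GFF}_\Omega$ is independent of $\xi_\mu$, and its covariance is the Dirichlet Green's function $G_\Omega(z_1,z_2)\sim-\frac1{2\pi}\log|z_1-z_2|$.
\end{thrm}

\begin{corl}
Let the $\Od$ be simply connected unions of cells of the grid $2\delta\Z^2$, or any other simply connected domains with uniformly bounded boundary height. Then all correlation functions of $\hbar_\delta$ converge to those of $\pi^{-1/2}\mathrm{GFF}_\Omega$.
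\end{corl}

\begin{rema}
(i) In the setup of \cite{CD26} the coupling function converges, and so $\mu_\delta$ converges modulo $1$. In general it does not. On a straight cylinder with $m$ rows, the difference of the average heights of the two boundaries lies in $\frac m2+\Z$. Its law is symmetric, because a horizontal shift exchanges the colors. Hence $\mu_\delta\in\frac m2+\Z$.

(ii) We do not reach the full conjecture for horizontal limit shapes, which allows boundary heights of size $o(\delta^{-1})$, and we do not claim that the conclusion fails for $\alpha\ge\frac12$. The exponent $\frac12$ is where the problem stops being one of small slopes for general $\Omega$. Near the tip of a slit, a harmonic function of size $\delta^{-1/2}$ can have increments of order one per lattice step.
\end{rema}

\subsection*{Organization of the paper}
In Section~\ref{sec:arg} we show that $K^{-1}(w,\cdot)$ has no zeros in a topological sense, and that its argument on the boundary is $\pi h-\frac12W$ up to a bounded error. In Sections~\ref{sec:energy} and~\ref{sec:K} we prove that this argument is within $O(1)$ of a harmonic function, and deduce Theorem~\ref{thm:K}. Sections~\ref{sec:bdry} and~\ref{sec:cum} contain the boundary estimates and the proof of Theorem~\ref{thm:cum}. The limit is identified in Section~\ref{sec:id}.

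\section{Proofs of Theorem~\ref{thm:K} and Theorem~\ref{thm:cum}}

\subsection{Notation and standard estimates}\label{sec:std}
Throughout Section~2 we rescale by $\delta^{-1}$, so that the mesh size is $1$. The \emph{bulk} is a fixed, sufficiently large compact subset of $\Omega$, rescaled. We write $d(z)=\dist(z,\pa\Od)$; on the cylinder we cap $d$ at $(10\delta)^{-1}$. For a square $w$ let $d_w(z)=\min(d(z),|z-w|)$. Constants do not depend on $\delta$ or $w$. Fix
\[
\alpha<\gamma<\tfrac12,\qquad\nu:=1-2\gamma .
\]
We use the following consequences of the Koebe and Beurling estimates and of Carath\'eodory convergence; see \cite{Gol69} for background.

\smallskip
(S1) The hyperbolic metric $|dz|/\rho$ of $\Od$ satisfies $\rho\asymp d$, $|\nabla^k\log\rho|\le C_kd^{-k}$ and $\Delta\log\rho=-\rho^{-2}$. Hence $-\Delta\rho^\varsigma\ge c\rho^{\varsigma-2}$ for small $\varsigma>0$. As in \cite{Anc86}, this gives Hardy's inequality $\int\chi^2d^{-2}\le C\int|\nabla\chi|^2$ for compactly supported $\chi$.

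(S2) The harmonic measures $\hm_j$ in $\Od$ are within $O((\delta d)^{1/2})$ of their boundary values, and $|\nabla\hm_j|\le C(\delta/d)^{1/2}$. Their matrix of Dirichlet products tends to the positive definite matrix $Q$.

(S3) There are conformal maps of $\Od$ onto circle domains that converge to such a map of $\Omega$. They send paths of length $t/\delta$ to sets of diameter $O(t^{1/2})$. We call two points \emph{$r$-separated} if their images are at distance at least $r$.

\smallskip
The fluxes of $\nabla a$ around the boundary components are $O(\delta^{-\alpha})$. By (S2), we can cancel them by adding $\sum c_j\hm_j$ with $c_j=O(\delta^{-\alpha})$, and this preserves Definition~\ref{def:flat}. This is the normalization used to define $\Psi$.

We also need a harmonic function that follows the winding. Let $\zeta=(z-w)^{-1}$ in the plane and $\zeta=\pi\delta\cot\pi\delta(z-w)$ on the cylinder. This is a coordinate on the sphere that compactifies the surface. Let $\psi_j$ map the component of the complement of $\pa_j\Od$ that contains $\Od$ onto $\{|\psi|>1\}$, with $\psi_j(w)=\infty$. By the distortion theorem for the class $\Sigma$, the single-valued function $\arg(d\psi_j/d\zeta)$ is Lipschitz for the hyperbolic metric of this component, with an absolute constant. In particular, it has bounded oscillation on $\pa_i\Od$ for $i\ne j$. Put
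\[
\omega:=\tfrac12\arg\zeta'+\tfrac12\sum_{j=0}^\fg\arg\frac{d\psi_j}{d\zeta},\qquad\text{so that}\quad|\nabla\omega|\le C/d_w .
\]
The monodromy of $\omega$ around $w$ is $-2\pi$. On $\pa_j\Od$ we have $\arg\psi_j'+W=\arg\psi_j+\mathrm{const}$. Therefore
\begin{equation}\label{eq:omega}
\omega+\tfrac12W\ \text{ has monodromy $-\pi$ and bounded oscillation over one turn of $\pa_j\Od$.}
\end{equation}
This remains true if $\omega$ is evaluated at distance $\frac14$ from the midpoints of the boundary sides, since $\psi_j$ extends univalently across each side by reflection.

\begin{proof}[Proof of Lemma~\ref{lem:ex}]
In case (a), let $a_j$ be the harmonic extension of $h|_{\pa_j\Od}$ to the domain of $\psi_j$. As $\alpha<\frac12$, Beurling's estimate gives the required bounds near $\pa_j\Od$. In case (b), take $w$ in the bulk and let $a_j=\pm\frac1{2\pi}\arg\psi_j'+c\arg\psi_j$, with $c=O(1)$ chosen to match the monodromy of $h$. The monodromies of $h$ add up to zero. Hence the $a_j$, restricted to collars of the boundary components, can be joined into a smooth function whose Laplacian is $O(\delta^{2-\alpha})$ and is supported in the bulk. It remains to subtract the Green potential of this Laplacian, which is $O(\delta^{-\alpha}(\delta d)^{1/2})=O(d^\alpha)$.
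\end{proof}

\subsection{The argument of the coupling function and its boundary values}\label{sec:arg}
Fix an arbitrary white square $w$ and let $F(b)=K^{-1}(w,b)$. At interior lattice points define
\[
f(p)=f_w(p):=\sum_{b\ni p}\eta_bF(b),\qquad\text{so that}\quad F(b)=\Re(\bar\eta_bf(p))\ \text{ for }b\ni p .
\]
At white squares $u$ we have the discrete Cauchy--Riemann equation
\begin{equation}\label{eq:CR}
\sum_{b\sim u}(b-u)\eta_bF(b)=\bar\eta_w\mathbf 1_{u=w}.
\end{equation}
For $u\neq w$ it says that $f$ maps the corners of $u$ to the corners of a possibly degenerate square, preserving the orientation. This is the square tiling of \cite{BSST40}, or the T-graph of \cite{KS04}. Away from $w$ and $\pa\Od$, the function $f$ is discrete harmonic on each coset of $2\Z^2$.

Since $F$ may vanish, we first perturb it. Each boundary component is a face of the graph, bounded by a closed walk $x_1\dots x_{2k}$. Draw in this face a new cycle $y_1\dots y_{2k}$ and \emph{rungs} $x_iy_i$. Call the resulting bipartite graph $\widehat\Omega$.

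\begin{lmma}\label{lem:hall}
The graph $\widehat\Omega$ with any one white and any one black vertex removed has a dimer cover.
\end{lmma}
\begin{proof}
Otherwise, by Hall's theorem, some nonempty proper set $S$ of white vertices has exactly $|S|$ neighbors. The edges that leave the union of $S$ and its neighbors do so from black vertices, and belong to no dimer cover of $\widehat\Omega$. Their duals contain a simple cycle that has black vertices on its left. This cycle crosses no edge $y_iy_{i+1}$. It cannot cross only rungs, since their colors alternate. Replace each crossing of a rung by the boundary sides in the corresponding corner. We obtain a closed lattice path along which $h$ grows by $\frac14$ at every step. Its length is four times the monodromy of $h$ along a simple loop, which is $O(\delta^{-\alpha})$. A loop this short is contractible and has no monodromy, a contradiction.
\end{proof}

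Choose real Kasteleyn signs on $\widehat\Omega$. We may assume that they extend $K$, because an even number of vertices was added to each face. Give the rungs generic weights in $(0,\varepsilon)$ and the other edges generic weights in $(1,1+\varepsilon)$. Let $F_\varepsilon=K_\varepsilon^{-1}(w,\cdot)$ and define $f_\varepsilon$ accordingly. By Lemma~\ref{lem:hall}, $F_\varepsilon$ vanishes nowhere. Also $F_\varepsilon\to F$ on $\Od$ as $\varepsilon\to0$.

A \emph{white corner} consists of two consecutive edges $bu,b'u$ at a white vertex $u$. We call it a \emph{change} if $F_\varepsilon(b)K_\varepsilon(b,u)$ and $F_\varepsilon(b')K_\varepsilon(b',u)$ have opposite signs. The next count goes back to Cauchy's rigidity theorem; cf.~\cite{GGT06}.

\begin{lmma}\label{lem:count}
There are no changes at $w$ and exactly two at every other white vertex of $\widehat\Omega$. In each face, all white corners except exactly one are changes.
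\end{lmma}
\begin{proof}
Let $\widehat\Omega$ have $2n$ vertices. At $u\ne w$ the terms $F_\varepsilon(b)K_\varepsilon(b,u)$ sum to zero, so there are at least two changes. This gives at least $2n-2$ in total. In a face of degree $2k$, the Kasteleyn condition says that the number of changes has the parity of $k-1$, so it is at most $k-1$. By Euler's formula these upper bounds sum to $2n-2$. Hence all the inequalities are equalities.
\end{proof}

Consider a white corner of the original graph, from $b$ to $b'$ counterclockwise around $u$. Let its angle be $\pi+\mathsf t$, and let it contain $\mathsf m$ changes of $\widehat\Omega$. Declare
\[
\vartheta(b')-\vartheta(b):=\pi(\mathsf m-1)-\mathsf t .
\]
Modulo $2\pi$, this is the increment of $\arg(\eta_bF_\varepsilon(b))$. By Lemma~\ref{lem:count}, the increments sum to zero around each interior lattice point and each white $u\ne w$, and to $-2\pi$ around $w$. Thus $\vartheta$ is a multivalued branch of $\arg(\eta_bF_\varepsilon(b))$ on $\Od\smallsetminus\{w\}$. Let $v(p)$ be the branch of $\arg f_\varepsilon(p)$ that lies within $\frac\pi2$ of $\vartheta(b)$ for both $b\ni p$. For a white square $u$ with interior corners let
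\[
\sigma(u):=\operatorname{diam}\{f_\varepsilon(p):p\in u\}\big/\max\nolimits_{p\in u}|f_\varepsilon(p)| .
\]

Now let $\varepsilon\to0$, with $\delta$ fixed, along a sequence for which all signs are constant and all ratios $F_\varepsilon(b)/F_\varepsilon(b')$ converge in $[-\infty,\infty]$. From now on $v$, $\sigma$ and ratios of values of $f$ denote the limits. They make sense even where $F=0$. We extend $v$ bilinearly to the squares. For a general point $z$ with $d_w(z)\ge20$, let $\sigma_*(z)$ be the maximum of $\sigma(u)$ over $|u-z|\le10$. Then $|\nabla v|\le C\sigma_*\le C$.

\begin{lmma}\label{lem:bv}
The function $v-\pi a-\omega$ is single-valued. There are constants $n_0,\dots,n_\fg$ such that it equals $n_j+O(1+\dist(\,\cdot\,,\pa_j\Od))$. The same holds with $\vartheta$ in place of $v$.
\end{lmma}
\begin{proof}
Follow an arc of a boundary walk with the domain on the left. At each vertex, the turning angle is the number $\mathsf t$ of the outer corner, and this corner contains $1+2\mathsf t/\pi$ boundary sides. Let $T_\circ$ and $T_\bullet$ be the total turning at white and at black vertices. The increments of $W$ and $h$ along the arc are
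\begin{equation}\label{eq:turn}
T_\bullet+T_\circ+O(1)\qquad\text{and}\qquad\tfrac1{2\pi}(T_\bullet-T_\circ)+O(1),
\end{equation}
with no error over a full turn.

Each face $x_ix_{i+1}y_{i+1}y_i$ contains one change. Each white $y_i$ has exactly one change in these faces, except for a single $y_i$ that has two. Hence the sum of $\mathsf m-1$ over the white vertices of the arc is $O(1)$, and it is $-1$ over a full turn. The increment of $\vartheta$ is therefore $-T_\circ+O(1)$. It follows that $\vartheta-\pi h+\frac12W$ has bounded oscillation and monodromy $-\pi$. We conclude by \eqref{eq:omega} and Definition~\ref{def:flat}, since all the functions involved have bounded increments between neighboring squares.
\end{proof}

\subsection{An energy inequality and a maximum principle for the argument}\label{sec:energy}

\begin{lmma}\label{lem:energy}
There are absolute constants $C_0,C,\tau_0>0$ with the following property. Let $D\subset\{d_w>20\}$ be open, and let $V=v-\varphi$ be single-valued. Assume that $\tau(z):=\sup_{B(z,3)}|\nabla\varphi|\le\tau_0$ in $D$. Let $I$ be an interval and $I^+$ its $C_0$-neighborhood. If $V\notin I^+$ on $\pa D$, then
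\[
\int_{D\cap\{V\in I\}}\bigl(\sigma_*^2+|\nabla V|^2\bigr)\le C\int_{D\cap\{V\in I^+\}}\tau^2 .
\]
\end{lmma}
\begin{proof}
Let $\Theta'=1$ on the $\frac12C_0$-neighborhood of $I$ and $\Theta'=0$ elsewhere. For an oriented side $e$ of a black square $b$, the segment $f_\varepsilon(e)$ lies on the line $\{y:\Re(\bar\eta_by)=F_\varepsilon(b)\}$, which misses the origin. Using the branch $|\arg y-\vartheta(b)|<\frac\pi2$, put
\[
X(e):=-\int_{f_\varepsilon(e)}\Theta\bigl(\arg y-\varphi(b)\bigr)\,d\log|y| .
\]
The sum of $X$ around a black square vanishes, since it is the integral of a single $1$-form over a closed path in a line. Consider the union of the squares contained in $D$. As $V$ is Lipschitz and $C_0$ is large, the factor $\Theta$ is constant along each boundary cycle of this union. The sum of $X$ along such a cycle thus vanishes too. Hence $\sum_uX(\pa u)=0$, where the sum is over the white squares in $D$.

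The corners of $u$ are mapped to those of a rectangle $R_u$. It does not contain the origin, because $\vartheta$ has no monodromy around $u$. If $\sigma(u)=0$, then $X(\pa u)\to0$ as $\varepsilon\to0$. Otherwise $R_u$ is, for small $\varepsilon$, nearly a square and positively oriented. A circle $|y|=t$ meets it in at most four arcs, and
\[
X(\pa u)=\int_0^\infty\sum_{\rm arcs}[\Theta]\,\frac{dt}t ,
\]
where $[\Theta]$ is the counterclockwise increment of the factor $\Theta$ between the ends of the arc.

Let $\tau_u$ be the oscillation of $\varphi$ over the four neighbors of $u$. Along an arc of angular length $l$, the argument of $\Theta$ grows by at least $l-\tau_u$. So $[\Theta]\ge-\tau_u\mathbf 1_{l\le2\tau_u}$ always, and $[\Theta]\ge\frac12l-\tau_u\mathbf 1_{l\le2\tau_u}$ if $\Theta'=1$ on the relevant range. An arc with $l\le2\tau_u$ either passes within $O(\tau_ut)$ of a corner of $R_u$, or has both ends on one side and is nearly tangent to it. In both cases $\log t$ is within $O(\tau_u)$ of one of eight numbers. Also,
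\[
\int_0^\infty\sum_{\rm arcs}l\,\frac{dt}t=\int_{R_u}\frac{d^2y}{|y|^2}\ge\tfrac13\sigma(u)^2 .
\]
Thus $X(\pa u)\ge-C\tau_u^2$ for all $u$, and $X(\pa u)\ge\frac16\sigma(u)^2-C\tau_u^2$ if $u$ is within distance $10$ of $D\cap\{V\in I\}$. Finally, $X(\pa u)=0$ unless $V\in I^+$ on all of $u$. Summing over $u$ and using $|\nabla V|\le C\sigma_*+\tau$ proves the lemma.
\end{proof}

Taking $\varphi=0$ and $I$ a half-line, we see that on discs $v$ obeys the maximum and minimum principles up to an error $C_0$.

Let $\Lambda$ be a coset of $2\Z^2$ consisting of white squares, and let $\Delta_\Lambda$ be its Laplacian. On $\Lambda$ put $\tilde f(u)=\frac12\sum_{b\sim u}\eta_bF(b)$, which is the center of $R_u$, and $\ell=\log\tilde f$. By our convention $\Im\ell$ is always defined, and $\Im\ell=v+O(1)$. The real part is defined up to an additive constant wherever the ratios are finite and nonzero. There we interpolate $\ell$ bilinearly.

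\begin{lmma}\label{lem:reg}
For each $A>0$ there are $c,R_0>0$ with the following property. Let $R\ge R_0$ and $B(x,R)\subset\{d_w>20\}$. Assume that $v\le v(x)+A$ in this disc, or that $v\ge v(x)-A$ in it. Then, in $B(x,cR)$,
\[
\log f-\ell=O(R^{-1}),\qquad\bar\pa\ell=O(R^{-2}),\qquad\Delta_\Lambda\ell=O(R^{-4}).
\]
\end{lmma}
\begin{proof}
Let $v(x)=0$ and $v\le A$; the other case is symmetric. Put $T=A+2C_0+1$. Apply Lemma~\ref{lem:energy} with $I=[0,\infty)$ and a radial $\varphi$ that equals $-T$ in $B(x,R/2)$ and $T$ on $\pa B(x,R)$. It shows that the integral of $\sigma_*^2$ over $B(x,R/2)\cap\{v\ge-T\}$ is at most $CT^2$. Given a small $\epsilon_0>0$, the Cauchy--Schwarz inequality then provides $r\in[c(A,\epsilon_0)R,R/2]$ such that
\[
\int_{\pa B(x,r)\cap\{v\ge-T\}}\sigma_*\,|dz|\le\epsilon_0 .
\]
This circle contains a point where $v\ge-C_0$. Since $|\nabla v|\le C\sigma_*$, we get $v>-T$ on the whole circle. Hence the ratios of the values of $f$ within distance $3$ of the circle are $1+O(\epsilon_0)$.

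Normalize $f_\varepsilon$ by its maximum modulus in $B(x,r+3)$. The limit solves \eqref{eq:CR}, so by the maximum principle the ratios are $1+O(\epsilon_0)$ in all of $B(x,r)$. The standard estimates for discrete harmonic functions now bound its $k$th differences by $O(R^{-k})$ in a smaller disc.

Let $D_1,D_2$ be the differences, and $A_1,A_2$ the averages, of the values at $z\pm1$ and at $z\pm i$. For $\Phi=\eta F$ we have $(D_1+iD_2)\Phi=0$ and $\tilde f=(A_1+A_2)\Phi$. It follows that
\[
(A_1D_1+iA_2D_2)\tilde f=(A_1^2-A_2^2)D_1\Phi=\tfrac12D_1^3\Phi .
\]
Since $\tilde f$ is harmonic on $\Lambda$, the numbers $\tilde f(u')/\tilde f(u)-1$ at the horizontal and vertical neighbors $u'$ of $u$ have the form $\pm p+e$ and $\pm q-e$. Here $p,q=O(R^{-1})$, $e=O(R^{-2})$ and, by the last identity, $p+iq=O(R^{-3})$. The sum of these four numbers is zero, and the sums of their squares and of their cubes are $O(R^{-4})$. Expanding the logarithm gives the claims.
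\end{proof}

\begin{lmma}\label{lem:max}
Let $\varphi$ be a multivalued harmonic function in $\Od\smallsetminus\{w\}$ such that $v-\varphi$ is single-valued and $|\nabla\varphi|\le Ad_w^{\gamma-1}$ for $d_w\ge1$. Then, on $\{d_w\ge20\}$,
\[
\min_{d_w=20}(v-\varphi)-C_A\ \le\ v-\varphi\ \le\ \max_{d_w=20}(v-\varphi)+C_A .
\]
\end{lmma}
\begin{proof}
Let $s=\rho^{-\nu}+|\zeta'|^{\nu/2}$. By (S1), $s$ is bounded on $\{d_w\ge20\}$, and $\Delta_\Lambda s\ge cd_w^{-2-\nu}$ where $d_w$ is large. Let $\Im\ell-\varphi+s$ attain its maximum over $\Lambda\cap\{d_w\ge20\}$ at $u$, and suppose that $r=d_w(u)$ is large. Then $v\le v(u)+C_A$ in $B(u,r^{1-\gamma})$, so Lemma~\ref{lem:reg} gives $\Delta_\Lambda\ell(u)=O(r^{4\gamma-4})=O(r^{-2-2\nu})$. Also $\Delta_\Lambda\varphi(u)=O(r^{\gamma-4})$. Thus the Laplacian is positive at a maximum, which is impossible. So $r\le C_A$, and the upper bound follows because $v-\varphi$ is Lipschitz. The lower bound is symmetric.
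\end{proof}

\subsection{Proof of Theorem~\ref{thm:K}}\label{sec:K}

\begin{prop}\label{prop:f}
There are constants $L_0,C$ such that the following holds for every white square $w$.

\noindent\textup{(i)} On all black squares, $\vartheta=\pi a+\omega_*+O(1)$, where $|\nabla\omega_*|\le C/d_w$.

\noindent\textup{(ii)} If $r=d_w(z)\ge L_0$, then $f_w=c\exp(\Psi+\chi+O(r^{-\nu}))$ in $B(z,r/4)$. Here $c\in\C$ may be zero, and $\chi$ is holomorphic with $|\chi|\le C$.

\noindent\textup{(iii)} If $w$ is in the bulk and $\delta^{-1/4}\le|z-w|\le d(w)/4$, then
\[
f_w(z)=\frac{\bar\eta_w\,e^{\Psi(z)-\Psi(w)}}{\pi(z-w)}\bigl(1+O(\delta|z-w|)+o(1)\bigr).
\]
\end{prop}
\begin{proof}
To apply Lemma~\ref{lem:max} we must control the constants $n_j$ and the value of $v$ near $w$. Let $V=v-\pi a-\omega$ and $N=\max|n_i-n_j|$.

\emph{Step 1: $N\le\delta^{-\gamma}$ for small $\delta$.} Suppose not. Let $D=\{d_w>L\}$, with $L$ a constant so large that $\tau\le\tau_0$ in $D$ for $\varphi=\pi a+\omega$. On $\pa D$, the function $V$ is within $O(1)$ of one of $\fg+2$ numbers: the $n_j$ and its value near $w$. Hence there is an interval $I_*$ of length $cN$, between $\min n_j$ and $\max n_j$, that contains no boundary value.

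Write $e(I)=\int_{D\cap\{V\in I\}}|\nabla V|^2$. Let $I_0$ be the middle third of $I_*$, and let $I_{k+1}$ be the $T$-neighborhood of $I_k$, where $T\ge2C_0$. We have $\tau^2\le C\delta^{-2\alpha}d^{-2}+C|z-w|^{-2}$. Apply Lemma~\ref{lem:energy}, and then Hardy's inequality to a cutoff function of $V$. As long as $I_{k+1}\subset I_*$, this gives
\[
e(I_k)\le C\delta^{-2\alpha}\int_{D\cap\{V\in I_k^+\}}d^{-2}+C\log\tfrac1\delta\le C\delta^{-2\alpha}T^{-2}e(I_{k+1})+C\log\tfrac1\delta .
\]
Take $T=C'\delta^{-\alpha}$ so that the coefficient of $e(I_{k+1})$ is at most $\frac12$. As $\gamma>\alpha$, we can iterate $10\log\frac1\delta$ times. Since $e(\R)\le C\delta^{-2}$, we obtain $e(I_0)\le C\log\frac1\delta$. On the other hand, the truncation of $V$ to $I_0$ extends by constants to $\Od$, and its values on two of the boundary components differ by $|I_0|$. By (S2), $e(I_0)\ge cN^2$, a contradiction.

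Put $\varphi_1=\pi a+\omega+\sum_{j=0}^\fg n_j\hm_j$. By Step 1 and (S2), $|\nabla\varphi_1|\le Cd_w^{\gamma-1}$ for $d_w\ge1$, and $v-\varphi_1=O(1)$ near $\pa\Od$. Let $m$ be the value of $\vartheta-\varphi_1$ at a neighbor of $w$. Let $\cG\ge0$ be the Green's function of $\Od$ with pole $w$, normalized so that $\cG=\log^+(d(w)/|z-w|)+O(1)$.

\emph{Step 2: $|m|\le C\log(2+d(w))$.} This is clear if $d(w)$ is bounded. Suppose that $m>A\log d(w)$; the other sign is symmetric. Lemma~\ref{lem:max} for $\varphi_1+A\cG$ gives
\[
v-\varphi_1\le m-A\log r+C_A\qquad\text{on the circle }|z-w|=r:=d(w)^{1/2}.
\]
In the annulus $L<|z-w|<r$ we have $|\nabla\varphi_1|\le C/|z-w|$, with $C$ independent of $A$. On its inner circle, $v-\varphi_1=m+O(1)$. Apply Lemma~\ref{lem:energy} in this annulus, with an interval lying between the two sets of boundary values. Together with the Dirichlet principle, it yields
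\[
(A\log r-C_A)_+^2/\log r\le C\log r .
\]
This fails if first $A$ and then $d(w)$ are large.

\emph{Step 3: proof of \textup{(i)} and \textup{(ii)}.} Let $\lambda=m/\log(2+d(w))$, which is bounded. Lemma~\ref{lem:max} gives
\begin{equation}\label{eq:v}
v=\varphi_1+\lambda\cG+O(1).
\end{equation}
So $v$ has bounded oscillation on discs of radius $c\min(d^{1-\gamma},|z-w|)$. By Lemma~\ref{lem:reg}, where $d_w$ is large,
\begin{equation}\label{eq:dbar}
|\bar\pa\ell|\le C\bigl(d^{2\gamma-2}+|z-w|^{-2}\bigr).
\end{equation}
Let $\Psi_1$ be holomorphic with $\Im\Psi_1=\pi a+\sum n_j\hm_j$. With $r=d_w(z)$, the Cauchy transform of $\bar\pa\ell$ over $B(z,r/2)$ is $O(r^{-\nu})$. Subtracting it from $\ell-\Psi_1$ leaves a holomorphic function whose imaginary part has bounded oscillation, by \eqref{eq:v}. This proves the representation in (ii) for $e^\ell$ and for $f_w$, with $\Psi_1$ in place of $\Psi$.

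Cover a loop around $\pa_j\Od$, lying in the bulk and far from $w$, by boundedly many such discs. Both $\Re\ell$ and $\Re\Psi$ are single-valued, so the flux of $\sum n_i\hm_i$ through this loop is $O(1)$. By (S2), $N=O(1)$. Now (ii) follows. Statement (i) follows from \eqref{eq:v} and, near the boundary, from Lemma~\ref{lem:bv}.

\emph{Step 4: proof of \textup{(iii)}.} The function $\ell-\Psi+\log(z-w)$ is single-valued in the annulus $2L_0\le|z-w|\le d(w)/2$. By Step 3, it has bounded oscillation on each boundary circle. By the Cauchy--Pompeiu formula and \eqref{eq:dbar}, it equals
\[
\mathrm{const}+O(\delta|z-w|)+O(|z-w|^{-\nu})\qquad\text{for}\quad4L_0\le|z-w|\le d(w)/4 .
\]
For $|z-w|\asymp\delta^{-1/4}$ we have $\Psi(z)-\Psi(w)=o(1)$, so $f_w=c(1+o(1))/(z-w)$ there. Sum \eqref{eq:CR} against a smooth cutoff $\phi$ at this scale that equals $1$ near $w$. Summation by parts gives $\bar\eta_w=-\int f_w\bar\pa\phi+o(|c|)=\pi c+o(|c|)$.
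\end{proof}

Exchanging the colors replaces $h$ by $-h$. So the proposition also holds for
\[
g_b(p):=\sum_{w\ni p}\eta_wK^{-1}(w,b),
\]
with $-a,-\Psi$ in place of $a,\Psi$ and with the opposite sign of the pole.

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Use (iii) near $w$ and then (ii) along a chain of discs. For $w$ in the bulk, $\delta^{-1}e^{\Psi(w)-\Psi}f_w$ is bounded on compact sets away from $w$, and is locally within $o(1)$ of a holomorphic function. Hence the same is true of $P_\delta^{[s,+]}(p,\cdot)$ and, using $g_b$, of $P_\delta^{[+,t]}(\cdot,q)$. Since $P_\delta^{[-s,-t]}=\overline{P_\delta^{[s,t]}}$, the Arzel\`a--Ascoli theorem gives subsequential limits with the stated holomorphicity. The monodromy of $h$ is an integer, so $\eta e^{\Psi}$ and $\eta e^{-\Psi}$ have the same sign monodromy. Finally, $\sum_{w\ni p}|\eta_w|^2=2$ and $\sum_{w\ni p}\bar\eta_w^2=0$. So (iii) shows that the two functions in the statement are bounded near the diagonal, and their singularities are removable.
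\end{proof}

\subsection{Estimates near the boundary}\label{sec:bdry}
Given two \emph{sources} $w$ and $b$, consider the flow
\[
J(b'w'):=K^{-1}(w,b')K(b',w')K^{-1}(w',b)
\]
on the edges of the graph; cf.~\cite{Rus18,CLR23}. Its divergence is $\pm K^{-1}(w,b)$ at the sources and zero elsewhere. So it has a local primitive $H$ on lattice points, which grows by $J$ along a side with black on the left. The function $H$ is constant along the boundary.

Away from the sources, $H$ satisfies the \emph{maximum principle}. Indeed, for the perturbed weights of Section~\ref{sec:arg}, the product of the four values of $J$ around an interior lattice point is negative by the Kasteleyn condition. So this point is not a local extremum, and we let $\varepsilon\to0$.

Write $f=f_w$, $g=g_b$ and $\cE=\rho|fg|$. Along a side with displacement $\mathsf e$ and adjacent white square $w'$, the increment of $H$ is
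\[
-\tfrac12\Im(fg\,\mathsf e)-\tfrac12\eta_{w'}^2\Im(f\bar g\,\mathsf e).
\]
The sign $\eta_{w'}^2$ alternates along straight lines. Suppose that $d=d(p)\ge L_0$ and that there is no source in $B(p,d)$. The factors $e^{\pm\Psi}$ cancel in $fg$, so Proposition~\ref{prop:f}(ii) gives, in $B(p,d/5)$,
\begin{equation}\label{eq:H}
fg=ce^\chi\bigl(1+O(d^{-\nu})\bigr),\qquad H=H(p)-\tfrac12\Im\int_pce^\chi\,dz+O\bigl(d^{-\nu}\cE(p)\bigr),
\end{equation}
with $\chi$ holomorphic and $|\chi|+d|\chi'|\le C$. In particular, for large $d$,
\begin{equation}\label{eq:osc}
H-H(p)\ \text{ takes values above $c\cE(p)$ and below $-c\cE(p)$ in $B(p,d/5)$.}
\end{equation}
The following lemma takes the place of an explicit boundary condition.

\begin{lmma}\label{lem:desc}
There are constants $L,C_1,C$ with the following property. Suppose that $d(p)\ge2L$ and that no source is joined to $p$ by a path in $\Od$ of length at most $C_1d(p)$. Then there is a lattice path from $p$ to $\pa\Od$, of length at most $C_1d(p)$, along which $\sum|J|\le C\cE(p)$.
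\end{lmma}
\begin{proof}
By (S1) and \eqref{eq:H}, the logarithms of $\rho$ and of $\rho|e^\chi|$ have Laplacian $-\rho^{-2}$ and gradient $O(1/d)$. Fix a small $\varsigma>0$. Then the means of $\rho^\varsigma$ and $(\rho|e^\chi|)^\varsigma$ over a circle of radius $d/8$ are at most $1-c$ times their values at the center. Put
\[
\Pi:=\bigl(\rho/\rho(p)\bigr)^\varsigma+\bigl(\cE/\cE(p)\bigr)^\varsigma .
\]
If $\cE(p)=0$, omit the second term; in this case $\cE$ vanishes at all the points below. For $L$ large, the errors in \eqref{eq:H} are negligible compared with $c$. So we can find lattice points $p=p_0,p_1,\dots$ with
\[
|p_{k+1}-p_k|\le d(p_k)/7\qquad\text{and}\qquad\Pi(p_{k+1})\le(1-\tfrac c2)\Pi(p_k),
\]
until we reach a point $x$ with $L\le d(x)<2L$. Both $d(p_k)/d(p)$ and $\cE(p_k)/\cE(p)$ decay geometrically. Hence the path through these points has length $O(d(p))$, stays away from the sources if $C_1$ is large, and satisfies $\sum|J|\le C\cE(p)$.

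It remains to get from $x$ to the boundary. Let $S_r$ be the set of squares at $\ell^1$-distance $r$ from $x$. Let $r_*\le4L$ be the first $r$ for which $S_r$ contains a square outside $\Od$. For $r<r_*$, let $M_r$ be the maximum of $|F|$ on $S_1\cup\dots\cup S_r$. The black squares of $S_r$ form two diagonal rows of $r$ squares each. Two consecutive squares $b',b''$ of a row have a common white neighbor $u\in S_{r-1}$, and the equation at $u$ gives
\[
|F(b')K(b',u)+F(b'')K(b'',u)|\le2M_{r-1}.
\]
Suppose that $M_r>4rM_{r-1}$. Then $|F|>2M_{r-1}$ along a whole row, so all $r-1$ white corners along it are changes. Thus $\vartheta$ varies by $\frac\pi2(r-1)$ between the ends of the row. But Proposition~\ref{prop:f}(i), integrated along the segments from $x$ to these ends, bounds this variation by $Cr^\gamma$. This is impossible for $r\ge r_0$, where $r_0$ does not depend on $L$.

For $L$ large, Proposition~\ref{prop:f}(ii) gives $M_{r_0}\le C|f(x)|$. Hence $M_{r_*-1}\le C_L|f(x)|$, and the same argument applies to $K^{-1}(\cdot,b)$ and $g$. A monotone lattice path from $x$ to the nearest corner of a missing square of $S_{r_*}$ borders only squares of $S_1\cup\dots\cup S_{r_*-1}$. Along it, $\sum|J|\le C_L\cE(x)\le C\cE(p)$.
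\end{proof}

\begin{lmma}\label{lem:holder}
There is $\beta>0$ with the following property. If both sources contain a lattice point $o$ of the bulk and an edge $e$ is $r$-separated from $o$, then $|J(e)|\le C_r\delta^{1+\beta}d(e)^{\beta-1}$.
\end{lmma}
\begin{proof}
Let $U_t$ be the component of $\{d>t\}$ that contains $o$. Let $t_*=c/\delta$, with $c$ small. By Proposition~\ref{prop:f}, $|fg|\le C\delta^2$ in $U_{t_*/4}$ away from $o$, which proves the claim there.

Fix $j$. For $t\le2t_*$, let $N_t$ be the part of $\overline{\Od}\smallsetminus U_t$ that is attached to $\pa_j\Od$. There $H$ is single-valued, and we normalize it to vanish on $\pa_j\Od$. Let $m(t)=\max_{N_t}|H|$, where $3L\le t\le t_*$. If $m(t)>0$, then by the maximum principle it is attained at a point $p$ within distance $1$ of $\pa U_t$. Lemma~\ref{lem:desc} gives $m(t)\le C\cE(p)$. In particular $m(t_*)\le C\delta$, and by \eqref{eq:osc}
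\[
m(2t)\ge m(t)+c\cE(p)\ge(1+c')m(t).
\]
Hence $m(t)\le C\delta(\delta t)^\beta$. Every edge $e\notin U_{t_*/4}$ is the center of a disc of radius $\frac15\min(d(e),t_*)$ that lies in some $N_t$ with $t=\min(2d(e),t_*)$. The bound on $J(e)$ follows from \eqref{eq:H} if $d(e)$ is large, and from $|J(e)|\le2m(C)$ otherwise.
\end{proof}

\begin{lmma}\label{lem:cyc}
If the edges $e_k=(b_kw_k)$, $1\le k\le n$, are pairwise $r$-separated, then for each $c\in\mathcal C_n$
\[
\prod_{k=1}^n|K^{-1}(w_k,b_{c(k)})|\le C_{n,r}\prod_{k=1}^n\delta^\beta d(e_k)^{\beta-1}.
\]
\end{lmma}
\begin{proof}
We may take $r$ small, and choose a bulk point $o$ that is $r$-separated from all the edges. We claim that, for $w=w_k$ and $b=b_{c(k)}$,
\begin{equation}\label{eq:fact}
|K^{-1}(w,b)|\le C\delta^{-1}|f_w(o)|\,|g_b(o)| .
\end{equation}
Indeed, $K^{-1}(w,b)$ is the flux of $J$ through any loop or cross-cut that separates $w$ from $b$. In the circle domain, draw a circle around the image of $w$ with radius between $r/4$ and $r/2$. We can choose it so that it either stays at a definite distance from the boundary or meets the boundary at a definite angle. In the second case, replace its two end pieces, of small fixed length, by the paths from Lemma~\ref{lem:desc}. By (S3), that lemma applies and the resulting cross-cut still separates $w$ from $b$.

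The rest of the curve has length $O(\delta^{-1})$ and lies in a compact set away from the sources. There $|f_wg_b|\le C|f_w(o)g_b(o)|$, by Proposition~\ref{prop:f}(ii) along a chain of discs. This proves \eqref{eq:fact}.

Multiply the bounds \eqref{eq:fact} and regroup the factors. It remains to note that
\[
|f_{w_k}(o)g_{b_k}(o)|\le\sum_{b',w'\ni o}|K^{-1}(w_k,b')K^{-1}(w',b_k)|\le C\delta^{1+\beta}d(e_k)^{\beta-1}
\]
by Lemma~\ref{lem:holder}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cum}}\label{sec:cum}
We now follow Kenyon's argument, in the form used in \cite{CLR23,CD26}. Choose pairwise separated paths from $\pa_0\Omega$ to the $z_k$. We make them of horizontal and vertical segments, together with short terminal segments to nearest points of $\pa\Omega$. In $\Od$, we follow a terminal segment until its remaining macroscopic length is $t_\delta$, where $t_\delta\to0$ slowly, and then go straight to the nearest point of $\pa\Od$.

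Write $\hbar_\delta(z_k)$ as the sum of its increments along the $k$th path. Since the dimers form a determinantal process, the joint cumulant of the indicators of $e_1,\dots,e_n$ is
\[
(-1)^{n-1}\sum_{c\in\mathcal C_n}\prod_kK(b_k,w_k)K^{-1}(w_k,b_{c(k)}).
\]
By Lemma~\ref{lem:cyc}, the terms in which some $e_k$ has $d(e_k)\le t/\delta$ contribute $O(t^\beta)$ in total. In the other terms, let $p_k$ be an endpoint and $\mathsf e_k$ the displacement of the side dual to $e_k$, and invert \eqref{eq:P}:
\[
K^{-1}(w,b)=\frac\delta2\sum_{s,t}\bar\eta_w^{[s]}\bar\eta_b^{[t]}\,e^{-\Psi(p)^{[s]}+\Psi(q)^{[t]}}P_\delta^{[s,t]}(p,q).
\]
Suppose that $w_k$ and $b_k$ carry the same index $s$. Then the exponentials at $p_k$ cancel, and the factor attached to $e_k$, including the sign of the height increment, is $(\delta\mathsf e_k/2i)^{[s]}$. If the indices differ, there is an extra factor $\pm e^{\pm2\pi ia(p_k)}$. Its sign alternates along straight lines, while $a$ changes by $o(1)$ per step. So these terms cancel in the limit; on the terminal segments we use staircases with long steps for this purpose. What remains is a Riemann sum for the integral of $\cA_n$.

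For the last statement, write $\hbar_\delta(z_1)-\hbar_\delta(\pa_j\Od)$ as a sum along the shortest segment from $z_1$ to the boundary. For the other variables, fix two systems of paths with different boundary ends. If $z_1$ is close enough to $\pa_j\Omega$, the segment is uniformly separated from one of the systems. Lemma~\ref{lem:cyc} then bounds the difference of the cumulants by $C\dist(z_1,\pa\Omega)^\beta$. \qed

\section{Identification of the limit}\label{sec:id}

We return to the macroscopic scale and fix a subsequence as in Theorem~\ref{thm:K}. That correlations of this form must be those of a compactified free field is the content of \cite[Lemma~7.3]{CLR23}, \cite[Section~3]{CD26} and \cite{Bas25}. To keep the paper self-contained, we give a short proof adapted to our situation.

\subsection{Structure of the cumulants}

\begin{prop}\label{prop:cum}
For $n\ge2$ and each configuration,
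\[
\kappa_n(z_1,\dots,z_n)=\frac{\mathbf 1_{n=2}}\pi\,G_\Omega(z_1,z_2)+\sum_{j_1,\dots,j_n=1}^\fg\kappa_n(\pa_{j_1}\Omega,\dots,\pa_{j_n}\Omega)\prod_{k=1}^n\hm_{j_k}(z_k).
\]
\end{prop}
\begin{proof}
By Theorem~\ref{thm:K}, the form $\cA_2+\frac1{2\pi^2}\Re\frac{dz_1dz_2}{(z_1-z_2)^2}$ is regular on the diagonal. For $n\ge3$, a pole at $z_j=z_k$ can only come from cycles in which $j$ and $k$ are neighbors and $s_j=s_k$. Exchanging $j$ and $k$ in such a cycle reverses the residue. So these poles cancel, and $\cA_n$ is regular in $\Omega^n$ by Hartogs's theorem.

Hence $\kappa_n-\mathbf 1_{n=2}\pi^{-1}G_\Omega$ extends to a harmonic function of $z_1$ in all of $\Omega$. By Theorem~\ref{thm:cum}, its boundary values on $\pa_j\Omega$ equal $\kappa_n(\pa_j\Omega,z_2,\dots,z_n)$, which is zero for $j=0$. We expand it in harmonic measures and repeat the argument in the other variables.
\end{proof}

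\subsection{The instanton component}
By Theorem~\ref{thm:cum}, all moments of $\mathbf k_\delta-\E\mathbf k_\delta$ converge. Pass to a further subsequence along which this vector converges in law to a vector $\xi$, and $\E\mathbf k_\delta$ converges modulo $\Z^\fg$. Then $\xi$ takes values in a coset of $\Z^\fg$, and its cumulants are the coefficients in Proposition~\ref{prop:cum}. We find its law by perturbing the Cauchy--Riemann operator, a device used for dimers in \cite{Dub15,Bas23}.

\begin{prop}\label{prop:xi}
The vector $\xi$ has the law of $\xi_\mu$ for some $\mu\in\R^\fg$.
\end{prop}
\begin{proof}
Choose smooth functions $\phi_1,\dots,\phi_\fg$ such that $\phi_j=1$ near $\pa_j\Omega$ and $\phi_j=0$ near the other boundary components. For $x\in\R^\fg$ put $\phi_x=\sum x_j\phi_j$ and
\[
A_x:=\diag(-i\pi\bar\pa\phi_x,\ i\pi\pa\phi_x),\qquad\Xi:=\tfrac1{2i}\diag(dz,\,-d\bar z).
\]
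View the matrix $P=(P^{[s,t]})$ as an integral operator on $L^2$ sections over a compact set that contains the supports of the $\nabla\phi_j$. Its kernel is $O(|z_1-z_2|^{-1})$, so it belongs to the Schatten class $S_4$.

Pair the form $\cA_n$ in each variable with $\pi\nabla\phi_x$. This turns $\Xi$ into $A_x$ and $d\hm_j$ into $\pi(Qx)_j$. By Proposition~\ref{prop:cum}, the $n$th cumulant of $\pi x\cdot Q\xi$ is $(-1)^{n-1}(n-1)!\tr(PA_x)^n$ for $n\ge4$. Therefore, as power series,
\[
Z(x):=\E e^{\pi x\cdot Q\xi}=e^{\mathsf p(x)}\det\nolimits_4(1+PA_x),
\]
where $\mathsf p$ is a polynomial. The regularized determinant is entire, and vanishes exactly when $1+PA_x$ is not invertible \cite[Chapter~9]{Sim05}. So $\xi$ has all exponential moments. Since $Z>0$, the operator $1+PA_x$ is invertible for all real $x$.

Let $P_x=(1+PA_x)^{-1}P$ and $m(x)=\E[\xi e^{\pi x\cdot Q\xi}]/Z(x)$. Pair $\cA_{n+1}$ with $\pi\nabla\phi_x$ in $n$ of its variables, leaving the last variable $z$ near $\pa\Omega$. Divide by $n!$ and sum over $n\ge1$. We have $\int\nabla\phi_x\cdot\nabla G_\Omega(z,\cdot)=\phi_x(z)-\sum x_j\hm_j(z)$, and $d\phi_x(z)=0$. So Proposition~\ref{prop:cum} gives
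\begin{equation}\label{eq:mean}
\sum_{j=1}^\fg\bigl(m_j(x)-x_j\bigr)\,d\hm_j(z)=\tr\bigl[\Xi\cdot(P_x-P)(z,z)\bigr]
\end{equation}
for small $x$. By analyticity, this holds for all real $x$.

We claim that the right-hand side is $\Z^\fg$-periodic. Let $\mathbf e_j$ be a basis vector, $A=A_{\mathbf e_j}$ and $U=\diag(e^{-i\pi\phi_j},e^{i\pi\phi_j})$. Then $U=\pm1$ near each boundary component. The flows $J$ have zero flux through a loop that runs close to a boundary component. Passing to the limit as in Section~\ref{sec:cum}, we get $\oint P(z_1,z)\,\Xi\,P(z,z_2)=0$ along such a loop. So Stokes's formula for the form $P(z_1,z)U(z)\Xi P(z,z_2)$ has no boundary term, and it reads
\[
UP-PU+PAUP=0,\qquad\text{that is,}\qquad(1+PA)\,UPU^{-1}=P .
\]
As $U$ commutes with $A_x$, it follows that $1+PA_{x+\mathbf e_j}=(1+PA)\,U(1+PA_x)U^{-1}$. Hence $P_{x+\mathbf e_j}=UP_xU^{-1}$. Since $U$ is a scalar constant near $z$, the claim follows.

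The forms $d\hm_j$ are linearly independent on every open set, so \eqref{eq:mean} gives $m(x+\mathbf e_j)=m(x)+\mathbf e_j$. Since $\nabla\log Z=\pi Qm$, we obtain $Z(x+\mathbf e_j)=c_je^{\pi(Qx)_j}Z(x)$ with $c_j>0$. By uniqueness of the Laplace transform,
\[
\P[\xi=y]\,e^{\pi(Qy)_j}=c_j\,\P[\xi=y-\mathbf e_j].
\]
Thus $\P[\xi=y]\,e^{\frac\pi2y\cdot Qy}$ is multiplied by a constant under each unit translation. It is therefore the exponential of an affine function on the coset that carries $\xi$. As $\E\xi=0$, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
It suffices to show that every sequence $\delta\to0$ has a subsequence along which (i) and (ii) hold. Take the subsequence constructed above. By Proposition~\ref{prop:xi}, after deterministic integer translations, $\mathbf k_\delta$ converges in law and with all moments to a discrete Gaussian vector with some center $\mu$. In particular the means converge, so $\mu_\delta\to\mu$ after the same translations. On $\Z^\fg$, convergence in law implies convergence in total variation, which gives (i).

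The right-hand side in Proposition~\ref{prop:cum} is the $n$th connected correlation function of $\mathfrak h_\mu$. Moments are polynomials in cumulants, and those of $\mathfrak h_\mu$ are continuous and $\Z^\fg$-periodic in $\mu$. Hence Theorem~\ref{thm:cum} gives (ii). \qed

\end{document}
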